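\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\g}{\mathfrak g}
\newcommand{\nc}{\nleftrightarrow}
\newcommand{\eps}{\varepsilon}
\newcommand{\cg}{c_{\rm gap}}
\newcommand{\tm}{T_{\rm mix}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

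\title[Glauber dynamics on nonamenable graphs at all temperatures]
{Glauber dynamics on nonamenable graphs:\\ optimal mixing at all temperatures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Ising Glauber dynamics with $(+)$-boundary condition on finite subsets of a nonamenable graph. Suppose that the graph is transitive and has Yu's property A, as every regular hyperbolic tiling does. We prove that at every temperature the spectral gap is bounded below uniformly over all finite subsets, and that the mixing time on $n$ vertices is $O(\log n)$. Both orders are optimal. Bianchi had obtained a uniform gap and mixing time $O(n)$ at very low temperature, on balls of growing graphs. To treat the critical point, we show that the critical two-point function is bounded on $\ell^2$ for every transitive nonamenable graph. For general growing graphs we improve Bianchi's mixing bound to $O(\log n)$, and we show by an example that mixing can be exponentially slow at intermediate temperatures.
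\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the extent to which a $(+)$-boundary condition speeds up the Glauber dynamics of the Ising model. Let $G=(V,E)$ be an infinite graph and let $\Lambda\subset V$ have $n$ vertices. The Gibbs measure at inverse temperature $\beta>0$, with zero field and $(+)$-boundary condition, is
\begin{equation}\label{gibbs}
\mu(\sigma)=\mu_\Lambda(\sigma)\propto\exp\Big(\beta\sum_{xy\in E:\,\{x,y\}\cap\Lambda\ne\emptyset}\sigma_x\sigma_y\Big),\qquad \sigma\in\{\pm1\}^\Lambda,
\end{equation}
where $\sigma\equiv+1$ outside $\Lambda$. The dynamics resamples each spin of $\Lambda$ at rate one from its conditional law.

On squares of $\mathbb Z^2$ at low temperature the spectral gap tends to zero even with this boundary condition \cite{BM}, and polynomial mixing was proved only recently \cite{GG}. On balls of a regular tree, in contrast, Martinelli, Sinclair and Weitz \cite{MSW} obtained a uniform gap and mixing time $O(\log n)$ at all temperatures.

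Bianchi \cite{Bi} treated a class of nonamenable graphs with cycles, the \emph{growing} graphs, which includes the hyperbolic tilings of high enough degree. The main theorem of \cite{Bi} gives, for $\beta\gg1$, a uniform gap on balls, and hence mixing time $O(n)$. That paper suggests that the gap should be uniform at all temperatures, and leaves the intermediate range open. For balls in hyperbolic tilings a polynomial bound holds at every temperature \cite{BKMP}. On transitive graphs the range $\beta<\beta_c$ is covered by \cite{DSS,BD}. Relaxation within one phase has also been studied on random regular graphs \cite{LS,PS}. We know of no earlier result that gives a uniform gap at all temperatures on any hyperbolic tiling.

We prove a uniform gap and mixing time $O(\log n)$ for all $\beta$ and all finite $\Lambda$, on every transitive nonamenable graph with property A. This settles Bianchi's question for all regular hyperbolic tilings, with no condition on the degree. For growing graphs in general the answer is negative: we construct one on which mixing is exponentially slow in an interval of temperatures. At low temperature we obtain the optimal mixing time on balls of every growing graph.

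Section 2 contains the definitions and the statements. Section 3 proves an equilibrium estimate throughout the plus phase, and Section 4 converts it into bounds on the dynamics. Section 5 treats the critical point and Section 6 the growing graphs.

\section{The model: definitions and main results}

\subsection{Graph setting}
Throughout, $G$ is infinite, connected and simple, with degrees at most $\Delta$. We write $d$ for the graph distance, $B_r(x)$ for balls, and $\partial S$ for the set of edges with exactly one endpoint in $S$. The graph is \emph{nonamenable} if $\iota:=\inf|\partial S|/|S|>0$, where $S$ ranges over finite nonempty sets. Integrating over level sets then gives
\begin{equation}\label{coarea}
\sum_{xy\in E}|u_x-u_y|\ge\iota\sum_xu_x\qquad\text{for all summable }u\ge0 .
\end{equation}

\begin{definition}\label{defA}
$G$ has \emph{property A} if for every $\eps>0$ there is $b<\infty$ with the following property. For every finite $\Lambda$ and every weight $w:\Lambda\to[0,\infty)$, there is $Z\subset\Lambda$ with $w(Z)\le\eps w(\Lambda)$ such that each component of $\Lambda\setminus Z$ has at most $b$ vertices.
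\end{definition}

This is the weighted hyperfiniteness of Elek and Tim\'ar, which is equivalent to Yu's property A by \cite[Theorem 5.2]{Sako}. It holds for graphs of finite asymptotic dimension, in particular for Gromov hyperbolic graphs and their products, and for Cayley graphs of linear groups; see \cite{NY}. The hyperbolic tiling $\mathbb H(v,s)$, with degree $v$, $s$-sided faces and $(v-2)(s-2)>4$, thus has property A. It is also transitive and nonamenable \cite{HJL}.

\begin{definition}[\cite{Bi}]
$G$ is \emph{growing} with root $o$ if, for every vertex $x$, more than half of the neighbors of $x$ lie at distance $d(o,x)+1$ from $o$.
\end{definition}

Growing graphs are nonamenable, but they need not have property A.

\subsection{Ising model and correlation inequalities}
Define
\[
\beta_*=\inf\Big\{\beta:\ \inf_{\Lambda}\min_{x\in\Lambda}\mu_\Lambda(\sigma_x)>0\Big\}.
\]
On a nonamenable graph $\beta_*<\infty$, by the Peierls argument. On a transitive graph $\beta_*$ is the usual critical point $\beta_c$.

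We use the FKG inequality, monotonicity in boundary conditions, and the basic properties of the FK measure and the Edwards--Sokal coupling; see \cite{FV,Gri}. In particular, for increasing $f,g$ and $U\subset\Lambda$, both terms on the right of
\begin{equation}\label{total}
\Cov(f,g)=\mu\big[\Cov(f,g\mid\sigma_U)\big]+\Cov\big(\mu(f\mid\sigma_U),g\big)
\end{equation}
are nonnegative. For two configurations $\sigma,\sigma'$ put $s=(\sigma+\sigma')/2$ and $t=(\sigma-\sigma')/2$. We also need the following classical inequalities \cite{FV,Gin,Leb}. The last three concern nonnegative pair couplings, and $\av{\cdot\,;\cdot}$ denotes covariance.
\begin{itemize}
\item[(Gr)] (Griffiths.) Call a function \emph{positive definite} if it is a nonnegative combination of products of spins. Consider a measure with weight $e^H$, where $H$ is positive definite, or a limit of such measures. Then positive definite functions have nonnegative means and covariances. Hence their means increase when the weight is multiplied by a positive definite function.
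\item[(Gi)] (Ginibre.) If $\sigma,\sigma'$ are independent, with the same couplings and with fields $h\ge|h'|$, then every monomial in the variables $s_x,t_x$ has nonnegative mean.
\item[(GHS)] For nonnegative fields, $\av{\sigma_x;\sigma_y}$ is nonincreasing in the fields.
\item[(Le)] (Lebowitz.) In zero field, $\av{\sigma_x\sigma_y;\sigma_u\sigma_v}\le\av{\sigma_x\sigma_u}\av{\sigma_v\sigma_y}+\av{\sigma_x\sigma_v}\av{\sigma_u\sigma_y}$.
\end{itemize}

\subsection{Glauber dynamics and mixing time}
Let $\mu_B$ and $\Cov_B$ denote mean and covariance given the spins outside $B$. The generator is $\mathcal Lf=\sum_{x\in\Lambda}(\mu_xf-f)$, the semigroup is $P_t=e^{t\mathcal L}$, and the Dirichlet form is $\cD(f,g)=\sum_x\mu[\Cov_x(f,g)]$. We set
\[
\cg=\inf_{\Var f>0}\frac{\cD(f,f)}{\Var f},\qquad
\tm=\inf\Big\{t:\ \max_\sigma\|P_t(\sigma,\cdot)-\mu\|_{\rm TV}\le\frac1{2e}\Big\}.
\]
Write $M_w=\sum_xw_x\sigma_x$ for a weight $w$, $M_U=\sum_{x\in U}\sigma_x$ for a set $U$, and $M=M_\Lambda$. The next criterion is a weighted form of the monotone Poincar\'e inequality that Feng, Guo and Zhang \cite{FGZ} introduced for the random-cluster dynamics.

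\begin{lemma}\label{criterion}
Let $w>0$ and $\gamma>0$. If $\gamma\Cov(f,M_w)\le\cD(f,M_w)$ for all increasing $f$, then $\cg\ge\gamma$ and $\tm\le\gamma^{-1}\log(2e\,w(\Lambda)/\min w)$.
\end{lemma}

\begin{proof}
The semigroup preserves monotonicity, and $\frac{d}{dt}\Cov(P_tf,M_w)=-\cD(P_tf,M_w)$. Thus $\Cov(P_tf,M_w)\le e^{-\gamma t}\Cov(f,M_w)$. Take $f=\one_{+}/\mu(+)-\one_-/\mu(-)$, where $\pm$ are the constant configurations. This gives $P_tM_w(+)-P_tM_w(-)\le2w(\Lambda)e^{-\gamma t}$. So the monotone coupling of all initial states fails to coalesce by time $t$ with probability at most $e^{-\gamma t}w(\Lambda)/\min w$. Both bounds follow.
\end{proof}

\subsection{Main results}
We say that the dynamics is \emph{uniformly fast at $\beta$} if there is $c=c(G,\beta)>0$ such that, for every $n$ and every $\Lambda$ with $n$ vertices,
\[
\cg\ge c\qquad\text{and}\qquad\tm\le c^{-1}\log(2n).
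\]

\begin{theorem}\label{main}
Let $G$ be a transitive nonamenable graph with property A, for instance any $\mathbb H(v,s)$. Then the dynamics with $(+)$-boundary condition is uniformly fast at every $\beta$.
\end{theorem}

This is the combination of the next two theorems, each of which drops one hypothesis.

\begin{theorem}\label{super}
Let $G$ be a nonamenable graph of bounded degree with property A. Then the dynamics with $(+)$-boundary condition is uniformly fast at every $\beta>\beta_*$.
\end{theorem}

\begin{theorem}\label{crit}
Let $G$ be transitive and nonamenable, and let $\Gamma_\beta(x,y)=\av{\sigma_x\sigma_y}_\beta$ be the infinite-volume two-point function. Then $\sup_{\beta<\beta_c}\|\Gamma_\beta\|_{\ell^2\to\ell^2}<\infty$. Moreover, the dynamics is uniformly fast at every $\beta\le\beta_c$, for any boundary condition.
\end{theorem}

Part (a) of the last result contains the main theorem of \cite{Bi}.

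\begin{theorem}\label{grow}
{\rm(a)} Let $G$ be growing, $\eps\in(0,1)$ and $\beta\ge\beta_0(\Delta,\eps)$. With $(+)$-boundary condition, $\cg\ge1-\eps$ for every finite $\Lambda$, and $\tm\le C(\Delta,\eps)\log(2n)$ when $\Lambda=B_r(o)$.

{\rm(b)} There are a growing graph of bounded degree, an open interval $I\subset(\beta_*,\infty)$ and $c>0$ such that, for all $\beta\in I$, the dynamics with $(+)$-boundary condition has $\cg\le e^{-cn}$ on infinitely many balls $B_r(o)$.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item[(i)] The bounds have the optimal order. Testing with one spin gives $\cg\le1$, and $\tm=\Omega(\log n)$ by \cite{HS}.
\item[(ii)] By Theorem \ref{grow}(b), property A cannot be omitted from Theorem \ref{super}. We have not been able to decide whether it can be omitted from Theorem \ref{main}, where it is used only for $\beta>\beta_c$. We do not claim that the constants stay bounded as $\beta\downarrow\beta_c$.
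\item[(iii)] The operator bound in Theorem \ref{crit} is the Ising analogue of Hutchcroft's $\ell^2$ conjecture for percolation. That conjecture was proved for hyperbolic graphs in \cite{H1} and in general in the preprint \cite{OAI}; we use neither result. For the Ising model, mean-field behavior was known on highly nonamenable graphs \cite{Sch}, and continuity of the transition on unimodular ones \cite{H2}.
\end{enumerate}

The proof of Theorem \ref{super} has two parts. We first show that the clusters on which two independent samples disagree have exponential volume tails. We then use property A to cut $\Lambda$ into bounded blocks, and the tail bound to show that the cut contributes little to $\Cov(f,M)$. Theorem \ref{crit} rests on a martingale in a random walk expansion of $\Gamma_\beta$.

\section{Disagreement clusters in the plus phase}

In Sections 3 and 4, $G$ is nonamenable and $\beta>\beta_*$. Constants may depend on $G$ and $\beta$, but never on $\Lambda$.

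We use the two-replica clusters of Chayes, Machta and Redner \cite{CMR}. Under $\PP$, let $\sigma,\sigma'$ have law $\mu$ and let $(\xi_e)$ be Bernoulli variables of parameter $1-e^{-4\beta}$, all independent. A vertex $x$ is \emph{open} if $t_x=1$. An edge $e$ is \emph{open} if both of its endpoints are open and $\xi_e=1$. Let $\cC_x$ be the open cluster of $x$, which is empty if $x$ is not open, and let $\cC(S)=\bigcup_{x\in S}\cC_x$.

Since $\sigma_x\sigma_y+\sigma'_x\sigma'_y=2(s_xs_y+t_xt_y)$, the law of $t$ given $s$ is a free Ising model at inverse temperature $2\beta$ on $\{s=0\}$. Its Edwards--Sokal bonds are the edges $xy$ with $\xi_{xy}=1$ and $t_x=t_y\ne0$. Given $s$ and these bonds, the signs of $t$ on the clusters are therefore independent and uniform. Writing $\sigma^U$ for $\sigma$ with the spins in $U$ set to $-1$, we obtain
\begin{gather}
\Cov(F,\sigma_x)=2\E[F(\sigma)t_x]=2\E\big[F(\sigma)-F(\sigma^{\cC_x})\big],\label{swap}\\
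2\E\big[|\cC(S)|\bigm|t_S\equiv1\big]=\mu(M\mid\sigma_S\equiv+)-\mu(M\mid\sigma_S\equiv-).\label{swap2}
\end{gather}

The main result of this section is the following.

\begin{proposition}\label{tail}
There are $h_0>0$ and $C<\infty$ such that $\E e^{h_0|\cC_x|}\le C$ for all $x\in\Lambda$.
\end{proposition}

We derive it from a bound on the total influence of a set, which is proved in Sections \ref{sgood}--\ref{slin}.

\begin{proposition}\label{lin}
There is $K\ge1$ such that $\mu(M\mid\sigma_S\equiv+)-\mu(M\mid\sigma_S\equiv-)\le K|S|$ for all $S\subset\Lambda$.
\end{proposition}

\subsection{Proof of Proposition \ref{tail}}
The argument is modeled on the treatment of skinny clusters by Hermon and Hutchcroft \cite{HH}. Condition throughout on $t_x=1$, and put $\cC=\cC_x$ and $\Phi(h)=\E e^{h|\cC|}$.

Order the subtrees of $\Lambda$ by their number of vertices $|T|$, breaking ties arbitrarily. For $U\subset\cC$, let $T(U)$ be the first open tree that contains $U\cup\{x\}$. The event $\{T(U)=T\}$ is the intersection of $\{T\text{ open}\}$ with an event that is decreasing in $(\sigma,-\sigma',\xi)$. By FKG, \eqref{swap2} and Proposition \ref{lin},
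\[
\E\big[|\cC|\bigm|T(U)=T\big]\le\E\big[|\cC|\bigm|T\text{ open}\big]\le K|T|.
\]
Since $e^{h|\cC|}=\sum_{U\subset\cC}(e^h-1)^{|U|}$, it follows that
\begin{equation}\label{phiprime}
\Phi'(h)\le K\,\E\sum_{U\subset\cC}(e^h-1)^{|U|}|T(U)| .
\end{equation}

To bound $|T(U)|$, fix the spins and explore $\cC$ in rounds. Let $a=8K$, and let $r$ be a large integer. A round chooses as its \emph{center} a vertex that has been found but not yet scanned, the first center being $x$. It runs a breadth-first search from the center through vertices not yet found, scanning generations $0,\dots,r-1$. The round is \emph{long} if generation $r$ is nonempty. Let $L$ be the number of long rounds, so that $rL\le|\cC|$.

Every vertex is within $r$ open steps of the center of the round that found it. Every center other than $x$ was found in a long round. Hence
\begin{equation}\label{steiner}
|T(U)|\le1+rL+2r|U| .
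\end{equation}

Call a long round \emph{thin} if it finds at most $ar$ vertices. In a thin round, at least $r/2$ of the scanned generations have at most $2a$ vertices. Given the past, such a generation has no offspring with probability at least $e^{-8a\beta\Delta}$. So each round is thin with conditional probability at most $\vartheta^r$, where $\vartheta<1$ does not depend on $r$. Choose $r$ so that $ear\vartheta^r\le e^{-1}$. The probability that the first $k$ rounds include at least $j=\lceil k/(ar)\rceil$ thin ones is then at most $\binom kj\vartheta^{rj}\le e^{-j}$.

If $|\cC|=k$, there are at most $k$ rounds, and at most $k/(ar)$ long rounds are not thin. Therefore $\PP(|\cC|=k,\ rL>2k/a)\le e^{-k/(ar)}$. Insert this and \eqref{steiner} into \eqref{phiprime}, and use $\sum_{U\subset\cC}(e^h-1)^{|U|}|U|\le h|\cC|e^{h|\cC|}$. For $h\le h_0:=1/(2ar)$ we get
\[
\Phi'\le K\Phi+K\Big(\frac2a+2rh\Big)\Phi'+K\sum_kke^{-k/(2ar)}\le K\Phi+\frac12\Phi'+C .
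\]
As $\Phi(0)=1$, this bounds $\Phi(h_0)$.\qed

\subsection{Good domains}\label{sgood}
Contract $V\setminus\Lambda$ to a single vertex $\g$ with spin $+1$, keeping multiple edges. For $D\subset\Lambda$, let $G_D$ be the graph induced on $D\cup\{\g\}$. Let $\av\cdot_D$ be its Ising measure and $\phi_D$ its FK measure, with $p=1-e^{-2\beta}$. The boundary condition on $\Lambda\setminus D$ is thus free. Put $m^D_x=\av{\sigma_x}_D=\phi_D(x\leftrightarrow\g)$. We call $D$ \emph{$\kappa$-good} if
\[
\phi_D(U\nc\g)\le e^{-\kappa|U|}\qquad\text{for all }U\subset D .
\]
Each edge is closed with conditional probability at least $e^{-2\beta}$. So in a $\kappa$-good domain
\begin{equation}\label{goodcons}
m_x^D\ge1-e^{-\kappa},\quad\text{and every $U\subset D$ has at least $\tfrac{\kappa}{2\beta}|U|$ boundary edges in $G_D$.}
\end{equation}

\begin{lemma}\label{good}
There is $\kappa>0$ such that every finite $\Lambda$ is $\kappa$-good.
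\end{lemma}

\begin{proof}
We adapt the surface tension inequality of Lebowitz and Pfister \cite{LPf}. Fix $\beta'\in(\beta_*,\beta)$, and let $m>0$ be a lower bound for all magnetizations at $\beta'$. For $b\in[\beta',\beta]$, consider \eqref{gibbs} at inverse temperature $b$, with the extra factor $e^{aM_U}$. Let $Z(b,a)$ be its partition function and $m_x(b,a)$ its magnetization. For $a\ge0$ put
\[
\Psi(b,a)=\log\frac{Z(b,a)}{Z(b,-a)},\qquad u_x=1-\frac{m_x(b,-a)}{m_x(b,a)}\ge0 .
\]
Note that $u=0$ outside $\Lambda$. Applied to $t_xs_y$ and $s_xt_y$, (Gi) gives
\[
\av{\sigma_x\sigma_y}_{b,a}-\av{\sigma_x\sigma_y}_{b,-a}\ge m_x(b,a)\,m_y(b,a)\,|u_x-u_y| .
\]
By \eqref{coarea}, $\partial_b\Psi\ge m^2\iota\sum_{x\in U}(m_x(b,a)-m_x(b,-a))$. Also $\partial_a\Psi=\sum_{x\in U}(m_x(b,a)+m_x(b,-a))$. With $K_0=1/(m^2\iota)$, we conclude that
\begin{equation}\label{pde}
(\partial_a+K_0\partial_b)\Psi\ge2\sum_{x\in U}m_x(b,a).
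\end{equation}

Now fix an integer $k\ge2/m$, and set $a=(\beta-\beta')/(K_0k)$ and $b_j=\beta'+jK_0a$. The numbers $F_j=\log(Z(b_j,a)/Z(b_j,0))$ lie in $[ma|U|,a|U|]$. Integrate \eqref{pde} along the segment from $(b_{j-1},0)$ to $(b_j,a)$. Since $m_x$ increases with $b$, this gives $\Psi(b_j,a)\ge2F_{j-1}$.

Given an FK configuration in which $U\nc\g$, the mean of $M_U$ is zero, so the mean of $e^{-aM_U}$ is at least one. The FK measure increases with $b$, and so for $1\le j\le k$,
\[
\log\phi_\Lambda(U\nc\g)\le\log\frac{Z(b_j,-a)}{Z(b_j,0)}=F_j-\Psi(b_j,a)\le F_j-2F_{j-1}.
\]
The average of the right side over $j$ is at most $a|U|(1/k-m)\le-am|U|/2$.
\end{proof}

The next lemma says that a good domain can be repaired after a set has been deleted from it.

\begin{lemma}\label{prune}
Let $D$ be $\kappa$-good and $\emptyset\ne A\subset D$. There is a set $A'$ with $A\subset A'\subset D$ such that:
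\begin{enumerate}
\item[(i)] $|A'|\le C|A|$, and $D\setminus A'$ is $\kappa/2$-good;
\item[(ii)] $G_D$ contains at least $c|A|$ edge-disjoint paths of length at most $C$ from $A$ to $(D\setminus A')\cup\{\g\}$, with all inner vertices in $A'\setminus A$.
\end{enumerate}
The constants $c,C>0$ depend only on $\kappa$, $\beta$ and $\Delta$.
\end{lemma}

\begin{proof}
Let $A'$ maximize $\frac\kappa2|X|+\log\phi_D(X\nc\g)$ over $A\subset X\subset D$. The maximum is at least $-2\beta\Delta|A|$ and at most $-\frac\kappa2|A'|$, which bounds $|A'|$. Given the clusters of $A'$, on the event $A'\nc\g$, the remaining configuration is dominated by $\phi_{D\setminus A'}$. So for $U\subset D\setminus A'$,
\[
\phi_D(A'\cup U\nc\g)\ge\phi_D(A'\nc\g)\,\phi_{D\setminus A'}(U\nc\g).
\]
Maximality of $A'$ now gives (i). By \eqref{goodcons} and Menger's theorem, there are at least $\kappa|A|/(2\beta)$ paths as in (ii), without the restriction on length. Their total length is at most $\Delta|A'|$, so at least half of them have bounded length.
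\end{proof}

\subsection{Susceptibility of a good domain}

\begin{lemma}\label{susc}
If $D$ is $\kappa$-good, then $\sum_{y\in D}\av{\sigma_x;\sigma_y}_D\le C(\kappa,\beta,\Delta)$ for all $x\in D$.
\end{lemma}

\begin{proof}
Let $\E_D$ refer to two independent samples of $\av\cdot_D$, so that $s_\g=1$ and $t_\g=0$. Put $r_u=\av{\sigma_x;\sigma_u}_D/m_u^D$, with $r_\g=0$. Expanding $s$ and $t$ gives
\[
2\E_D[t_xt_us_v]-2\E_D[t_xt_vs_u]=m^D_um^D_v(r_u-r_v).
\]
Both expectations are nonnegative by (Gi). By \eqref{goodcons} and the level set argument of \eqref{coarea}, it suffices to prove
\begin{equation}\label{goal}
\sum_{(u,v)}\E_D[t_xt_us_v]\le C,
\end{equation}
where the sum runs over the oriented edges of $G_D$ with $u\in D$.

We use a two-replica version of the backbone expansion \cite{Aiz}. Let $\tau=\sigma\sigma'$. Call $u$ \emph{red} if $\tau_u=1$ and \emph{blue} otherwise. For an edge $e=uv$ put
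\[
o_e=s_us_v+t_ut_v,\qquad c_e=1+\theta\one\{\tau_u=\tau_v\},\qquad\theta=\cosh2\beta-1 .
\]
The weight of $e$ in the two replicas is
\begin{equation}\label{edge}
e^{2\beta o_e}=c_e+\sinh(2\beta)o_e=c_e\,(1+\tanh(2\beta)o_e).
\end{equation}
The function $o_e$ is positive definite, and $c_e$ is proportional to $e^{J\tau_u\tau_v}$ for some $J>0$.

Expand the product of the weights as a sum over the set $\eta$ of edges that contribute $\sinh(2\beta)o_e$. Each $\eta$ defines a walk from $x$: at the current vertex, scan the unscanned edges in a fixed order until an edge of $\eta$ is found, and cross it. Let $\gamma$ be a possible initial piece of this walk that stays in $D$, with vertex set $A$ and endpoint $u$. It determines the set $\bar\gamma$ of edges scanned so far, and the walk begins with $\gamma$ if and only if $\eta\cap\bar\gamma=\gamma$. The sum of the terms of all such $\eta$ is $w_\gamma\prod_{e\in\gamma}o_e$, where
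\[
w_\gamma=\sinh(2\beta)^{|\gamma|}\prod_{e\in\bar\gamma\setminus\gamma}c_e\prod_{e\notin\bar\gamma}e^{2\beta o_e}.
\]
Let $[F]_\gamma$ be $\sum_{\sigma,\sigma'}Fw_\gamma$ divided by the two-replica partition function.

Every $\eta$ contributes a nonnegative amount to $\E_D[s_x]\le1$, and $s_x\prod_{e\in\gamma}o_e=\one_{A\text{ red}}\,s_u$. Hence, for each $k\ge0$,
\begin{equation}\label{red}
\sum_{|\gamma|=k}[\one_{A\text{ red}}\,s_u]_\gamma\le1 .
\end{equation}

Suppose next that $\eta$ contributes to $\E_D[t_xt_us_v]$. Reversing both spins at one vertex shows that the odd vertices of $\eta$ in $D$ are those that occur an odd number of times among $x,u,v$. The $\eta$-component of $x$ must be blue, so it contains neither $v$ nor $\g$. By parity, the walk reaches $u$. Since $t_xt_u\prod_{e\in\gamma}o_e=\one_{A\text{ blue}}$, we get
\begin{equation}\label{blue}
\E_D[t_xt_us_v]=\sum_\gamma[\one_{A\text{ blue}}\,s_v]_\gamma ,
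\end{equation}
where $\gamma$ avoids $v$ and ends at its first visit to $u$. In particular $uv\notin\bar\gamma$.

Let $Q_\gamma$ be the probability measure proportional to $w_\gamma\one\{\tau\text{ is constant on }A\}$. By (Gr), $Q_\gamma(A\text{ red})\ge\frac12$, and $s_v$ is positively correlated with $\tau_x$. In the measure $Q_\gamma(\cdot\mid A\text{ red})$, which is symmetric in the two replicas, (Gr) also gives $\av{s_u}=\av{\sigma_u}\ge\av{\sigma_u\sigma_v}\av{\sigma_v}\ge\tanh(\beta)\av{s_v}$. Therefore
\[
[\one_{A\text{ blue}}\,s_v]_\gamma\le\frac{2\,Q_\gamma(A\text{ blue})}{\tanh\beta}\,[\one_{A\text{ red}}\,s_u]_\gamma .
\]
As $|A|\ge|\gamma|/\Delta$, the bound \eqref{goal} follows from \eqref{red}, \eqref{blue} and the next claim.
\end{proof}

\begin{claim}
$Q_\gamma(A\text{ blue})\le e^{-c|A|}$ for some $c=c(\kappa,\beta,\Delta)>0$.
\end{claim}

\begin{proof}
Take $A'$ from Lemma \ref{prune}, and put $D'=D\setminus A'$ and $\delta=1-e^{-\kappa/2}$. We first show that, for two independent samples of $\av\cdot_{D'}$ and any $W\subset D'$,
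\begin{equation}\label{glue}
\frac{\PP_{D'}(W\text{ blue})}{\PP_{D'}(W\text{ red})}\le(1-\delta^2)^{|W|}.
\end{equation}
Glue two copies of $G_{D'}$ along $W$, and call the two boundary vertices $\g$ and $\g'$. After reversing $\sigma'$ in the numerator, the left side becomes the ratio of the partition functions with $\sigma_\g=-\sigma_{\g'}$ and with $\sigma_\g=\sigma_{\g'}$. This ratio is the probability that no open path joins $\g$ to $\g'$, in the FK measure of the glued graph with $\g$ and $\g'$ wired.

That measure dominates $\phi_{D'}\otimes\phi_{D'}$. So the ratio is at most the probability that $I\cap I'\cap W=\emptyset$, where $I,I'$ are the clusters of $\g$ in two independent samples of $\phi_{D'}$. Since $D'$ is $\kappa/2$-good, this is at most $\phi_{D'}[(1-\delta)^{|I\cap W|}]$. The latter is the probability that $I$ misses an independent random set $W_\delta$ which retains each point of $W$ with probability $\delta$. Using goodness again, it is at most the mean of $(1-\delta)^{|W_\delta|}$. This proves \eqref{glue}.

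On every unscanned edge that meets $A'$, delete the positive definite factor $1+\tanh(2\beta)o_e$ of \eqref{edge}. By (Gr), this can only raise the probability that $A$ is blue. The edges that meet $A'$ now have weight $c_e$, up to constants; on $\gamma$, $c_e$ is itself constant. Expand these weights. This produces a random set $\zeta$ of edges along which $\tau$ is constrained to be constant.

Given the rest of $\zeta$, the endpoints of an edge have the same color with probability at least $\frac12$, by (Gr). Hence $\zeta$ dominates Bernoulli percolation of parameter $\theta/(2+\theta)$ on the edges that meet $A'$.

If $\zeta$ joins $A$ to $\g$, then $A$ is red. Otherwise, let $W$ be the set of vertices of $D'$ that $\zeta$ joins to $A$. By (Gr) we may drop all constraints except that $\tau$ be constant on $A\cup W$. Then \eqref{glue} bounds the conditional probability that $A$ is blue by $(1-\delta^2)^{|W|}$. In both cases this probability is at most $(1-\delta^2)^{j/\Delta}$, where $j$ is the number of paths from Lemma \ref{prune}(ii) that lie in $\zeta$. The variable $j$ dominates a binomial variable with at least $c|A|$ trials and a fixed positive success probability. The claim follows.
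\end{proof}

\subsection{Proof of Proposition \ref{lin}}\label{slin}
Let $\phi$ be the FK measure on $G_\Lambda$ with $S\ne\emptyset$ contracted to a point. Let $X\supset S$ be the cluster of $S$, and let $\cE=\{S\nc\g\}$. To sample $\mu(\cdot\mid\sigma_S\equiv-)$, draw $X$ from $\phi(\cdot\mid\cE)$, put minus spins on $X$, and sample $\av\cdot_{\Lambda\setminus X}$ elsewhere.

Let $X'$ be given by Lemma \ref{prune} with $D=\Lambda$ and $A=X$. For $y\notin X'$, monotonicity and (GHS) give
\[
\mu(\sigma_y\mid\sigma_S\equiv+)-m_y^{\Lambda\setminus X}\le\mu(\sigma_y\mid\sigma_{X'}\equiv+)-m_y^{\Lambda\setminus X'}\le\beta\sum_{\substack{x\in X',\ z\in\Lambda\setminus X'\\ x\sim z}}\av{\sigma_z;\sigma_y}_{\Lambda\setminus X'} .
\]
By Lemma \ref{susc}, the sum of the right side over $y$ is at most $C|X|$. The vertices of $X'$ contribute at most $2|X'|\le C|X|$. It remains to prove that
\begin{equation}\label{size}
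\phi\big[|X|\bigm|\cE\big]\le C|S| .
\end{equation}

As in \cite{HH}, we compare the number of contacts between two clusters with the fluctuations of an exploration. On $\cE$, let $T$ be the number of edges between $X$ and the cluster of $\g$. Along a path from Lemma \ref{prune}(ii), after its first edge, $m^{\Lambda\setminus X}$ changes by at most a factor $\coth\beta$ per step, by (Gr). At the end of the path it is at least $1-e^{-\kappa/2}$. So on $\cE$,
\begin{equation}\label{touch}
\phi[T\mid X]=\sum_{xy\in\partial X,\ y\notin X}m_y^{\Lambda\setminus X}\ge c|X| .
\end{equation}

Reveal one at a time the edges $e_1,\dots,e_N$ that meet the current cluster of $S$, until $\g$ is reached or no such edge remains. On $\cE$ we have $N\le\Delta|X|$. Let $\phi_j$ be the conditional law before step $j$, and let $p_j=\phi_j(e_j\text{ open})\ge\tanh\beta$. Put $Y=\sum_{j\le N}(p_j-\one_{e_j\text{ open}})$. By monotonicity of the FK measure,
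\begin{align*}
\phi_j\big[(p_j-\one_{e_j\text{ open}})\one_\cE\big]&=p_j(1-p_j)\big(\phi_j(\cE\mid e_j\text{ closed})-\phi_j(\cE\mid e_j\text{ open})\big)\\
&\ge p_j\,\phi_j(\cE,\ e_j\text{ closed and pivotal for }\cE).
\end{align*}
Summing over $j$ and using \eqref{touch}, we get $\phi[Y\mid\cE]\ge\tanh(\beta)\,\phi[T\mid\cE]\ge c\,\phi[|X|\mid\cE]$.

On the other hand, Hoeffding's lemma gives $\phi[e^{\lambda Y-\lambda^2N/8}]\le1$ for $\lambda>0$. By Jensen's inequality,
\[
\big(c\lambda-\lambda^2\Delta/8\big)\,\phi\big[|X|\bigm|\cE\big]\le-\log\phi(\cE)\le2\beta\Delta|S| .
\]
A small fixed $\lambda$ gives \eqref{size}.\qed

\section{Fast mixing in the plus phase}

\subsection{Plan of the proof}
We prove Theorem \ref{super} by checking Lemma \ref{criterion} with $w\equiv1$. For $Z\subset\Lambda$, let $Z^R=\{x\in\Lambda:d(x,Z)\le R\}$. The first step, which does not use property A, is the following.

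\begin{proposition}\label{local}
There are constants $R$ and $K_1$ such that, for every $Z\subset\Lambda$ and every increasing function $F$ of $\sigma_Z$,
\[
\Cov(F,M)\le K_1\Cov(F,M_{Z^R}).
\]
\end{proposition}

The second step applies this to a separating set $Z$ that is chosen according to the test function. Let $\nabla_xf$ be the value of $f$ with $\sigma_x=+1$ minus its value with $\sigma_x=-1$. Since $\Cov_x(f,\sigma_x)=2\mu_x(\sigma_x=+)\mu_x(\sigma_x=-)\nabla_xf$, \eqref{total} gives, for increasing $f$,
\begin{equation}\label{grad}
c\,\mu(\nabla_xf)\le\mu[\Cov_x(f,\sigma_x)]\le\Cov(f,\sigma_x).
\end{equation}

\subsection{Step 1: From cluster tails to localization of the covariance}
By \eqref{swap}, for every $U\subset\Lambda$,
\[
\Cov(F,M_U)=2\E\sum_{\cC}|\cC\cap U|\,\big(F(\sigma)-F(\sigma^{\cC})\big).
\]
The sum runs over the open clusters, and its terms are nonnegative. Let $\alpha>0$ be small, and call $\cC$ \emph{deep} if $|\cC\cap Z^R|\le\alpha|\cC|$. The clusters that are not deep contribute at most $\alpha^{-1}\Cov(F,M_{Z^R})$ to $\Cov(F,M)$.

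For a deep cluster, reverse the spins of $\cC\cap Z$ one at a time, following a fixed order on $Z$. The deep clusters then contribute $2\sum_{z\in Z}\sum_{k\ge1}k\,a_{z,k}$, where
\[
a_{z,k}=\E\big[\nabla_zF(\tilde\sigma);\ \cC_z\text{ deep},\ |\cC_z|=k\big],\qquad\tilde\sigma=\sigma^{\{y\in\cC_z\cap Z:\ y<z\}} .
\]
By \eqref{grad}, Proposition \ref{local} follows if we can choose $\alpha$ and $R$ so that
\begin{equation}\label{deep}
a_{z,k}\le Ce^{-h_0k/2}\mu(\nabla_zF).
\end{equation}

We use the following search twice. It begins by accepting $z$. It then repeatedly takes the first uninspected vertex that is joined to an accepted vertex by an edge with $\xi_e=1$, inspects it, and accepts or rejects it. It stops when $k$ vertices have been accepted or no candidate is left, and so makes at most $\Delta k$ inspections. An \emph{advice} is a set $I\subset\{1,\dots,\Delta k\}$ with $|I|\le\alpha k$. There are at most $b_k=(e\Delta/\alpha)^{\alpha k}$ of these.

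Let $\cA$ be the event that some set $Y\ni z$ of $k$ vertices is connected by edges with $\xi_e=1$, satisfies $|Y\cap Z^R|\le\alpha k$, and has $t\equiv1$ on $Y\setminus Z^R$. On the event in the definition of $a_{z,k}$, we have $(\tilde\sigma,\sigma',\xi)\in\cA$ and $\mu(\sigma)\le e^{2\beta\Delta\alpha k}\mu(\tilde\sigma)$. Moreover $\sigma$ can be recovered from $(\tilde\sigma,\sigma',\xi)$ and an advice: search for $\cC_z$, and let $I$ list the inspections at which a spin must be restored to $+1$. Since $\nabla_zF$ depends only on $\sigma_Z$ and $\cA$ is increasing in $\sigma$,
\begin{equation}\label{deep2}
a_{z,k}\le b_ke^{2\beta\Delta\alpha k}\,\E[\nabla_zF(\sigma);\cA]\le b_ke^{2\beta\Delta\alpha k}\,\mu(\nabla_zF)\,\PP(\cA\mid\sigma_Z\equiv+).
\end{equation}

We next remove the conditioning. For $u\notin Z^R$, \eqref{swap} and Proposition \ref{tail} give
\[
\sum_{y\in Z}\Cov(\sigma_u,\sigma_y)\le4\E\big[|\cC_u|;\ |\cC_u|>R\big]\le\eps_R,
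\]
where $\eps_R\to0$ as $R\to\infty$. Suppose that some spins have been pinned to $+1$. Every spin then equals $+1$ with probability at least $\frac12$. By (GHS), pinning one more spin $\sigma_y$ raises the probability of $\sigma_u=+1$ by at most $\frac12\Cov(\sigma_u,\sigma_y)$. Pinning all of $Z$ therefore multiplies that probability by at most $1+\eps_R$. By the chain rule, for $U\subset\Lambda\setminus Z^R$ and any $\eta$,
\begin{equation}\label{ratio}
\frac{\mu(\sigma_U=\eta\mid\sigma_Z\equiv+)}{\mu(\sigma_U=\eta)}\le\frac{\mu(\sigma_U\equiv+\mid\sigma_Z\equiv+)}{\mu(\sigma_U\equiv+)}\le(1+\eps_R)^{|U|}.
\end{equation}
The first inequality holds because the left side equals $\mu(\sigma_Z\equiv+\mid\sigma_U=\eta)/\mu(\sigma_Z\equiv+)$, which increases with $\eta$.

Now run the search with advice $I$ as follows. A vertex outside $Z^R$ is accepted if it is open. A vertex in $Z^R$ is accepted if the index of its inspection belongs to $I$. On $\cA$, the advice that accepts exactly the vertices of $Y\cap Z^R$ leads to $k$ accepted vertices.

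For a fixed $I$, the search reads $\sigma$ at no more than $\Delta k$ sites, all outside $Z^R$. By \eqref{ratio}, removing the conditioning costs at most a factor $(1+\eps_R)^{\Delta k}$. Under $\PP$, given a successful search, the at most $\alpha k+1$ accepted vertices of $Z^R$ are all open with probability at least $C^{-\alpha k-1}$. In that case $|\cC_z|\ge k$. By Proposition \ref{tail},
\[
\PP(\cA\mid\sigma_Z\equiv+)\le b_k(1+\eps_R)^{\Delta k}C^{\alpha k+1}e^{-h_0k},
\]
where $C$ does not depend on $\alpha$ or $R$. Together with \eqref{deep2}, this gives \eqref{deep} for small $\alpha$ and large $R$. Proposition \ref{local} is proved.\qed

\subsection{Step 2: The monotone Poincar\'e inequality}
Let $f$ be increasing, and put $w_x=\Cov(f,\sigma_x)\ge0$. Apply Definition \ref{defA} to the weight $z\mapsto w(B_R(z)\cap\Lambda)$, with $\eps=1/(2K_1\Delta^{R+1})$. This gives a set $Z$ with $w(Z^R)\le w(\Lambda)/(2K_1)$, such that the components $B$ of $\Lambda\setminus Z$ have at most $b$ vertices. The number $b$ depends neither on $f$ nor on $\Lambda$.

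The function $F=\mu(f\mid\sigma_Z)$ is increasing. By Proposition \ref{local} and \eqref{total},
\[
\Cov(F,M)\le K_1w(Z^R)\le\tfrac12\Cov(f,M).
\]
The components are independent given $\sigma_Z$, so \eqref{total} yields
\[
\tfrac12\Cov(f,M)\le\mu[\Cov(f,M\mid\sigma_Z)]=\sum_B\mu[\Cov_B(f,M_B)].
\]
The oscillation of $f$ over the configurations in $B$ is a sum of $|B|$ gradients, one at each site. Each configuration in $B$ has conditional probability at least $c^{\,b}$. Hence $\Cov_B(f,M_B)\le C\sum_{x\in B}\mu_B(\nabla_xf)$. By \eqref{grad}, $\Cov(f,M)\le C\cD(f,M)$, and Lemma \ref{criterion} completes the proof of Theorem \ref{super}.\qed

\section{Fast mixing up to the critical point}

In this section $G$ is transitive and nonamenable, of degree $\Delta$. The kernel $P$ of simple random walk has norm $\rho<1$ on $\ell^2(V)$. For $\beta<\beta_c$ we work in the infinite-volume free state. The susceptibility $\chi=\chi(\beta)=\sum_y\Gamma_\beta(x,y)$ is finite \cite{ABF,DT}, and $\|\Gamma_\beta\|\le\chi$. We may therefore assume that $\chi\to\infty$ as $\beta\uparrow\beta_c$. As in \cite{H1}, the main task is to separate $\|\Gamma_\beta\|$ from $\chi$.

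\begin{proposition}\label{little}
$\|\Gamma_\beta\|/\chi(\beta)\to0$ as $\beta\uparrow\beta_c$.
\end{proposition}

\subsection{Proof of Theorem \ref{crit}}
Applied to $t_xt_us_vs_y$ and $t_xt_vs_us_y$, (Gi) gives
\begin{equation}\label{four}
\av{\sigma_x\sigma_y;\sigma_u\sigma_v}\ge|\Gamma(x,u)\Gamma(v,y)-\Gamma(x,v)\Gamma(u,y)| .
\end{equation}
We have $\partial_\beta\Gamma(x,y)=\sum_{uv\in E}\av{\sigma_x\sigma_y;\sigma_u\sigma_v}$. In integrated form, this passes to infinite volume by (Le) and dominated convergence. By (Le), $\chi'\le\Delta\chi^2$ and $\|\Gamma\|'\le\Delta\|\Gamma\|^2$, and in particular $\chi$ is continuous. Summing \eqref{four} over $y$ and using \eqref{coarea}, we get
\[
\chi'\ge\chi\sum_{uv\in E}|\Gamma(x,u)-\Gamma(x,v)|\ge\iota\chi^2 .
\]
For $\beta'<\beta<\beta_c$, it follows that
\begin{equation}\label{ode}
\beta-\beta'\le\frac1{\iota\chi(\beta')},\qquad\frac1{\|\Gamma_\beta\|}\ge\frac1{\|\Gamma_{\beta'}\|}-\frac\Delta{\iota\chi(\beta')} .
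\end{equation}
By Proposition \ref{little}, the last expression is positive for some $\beta'$. This proves the operator bound.

By (Gr) and continuity in finite volume, the free two-point matrix of every finite $\Lambda$ obeys the same bound for all $\beta\le\beta_c$. Bauerschmidt and Dagallier \cite[Theorem 1.1 and the remark after it]{BD} bound the inverse log-Sobolev constant, for arbitrary external fields, in terms of $\beta$, $\Delta$ and the spectral radius of this matrix only. A boundary condition is such a field. A uniform log-Sobolev inequality gives $\cg\ge c$ and $\tm\le C\log(2n)$ \cite{SC}.\qed

\subsection{A random walk expansion}
We use an expansion of Brydges--Fr\"ohlich--Spencer type \cite{BFS}, in a form close to the self-repelling process of Sabot and Tarr\`es \cite{ST}. For finitely supported $\ell:V\to[0,\infty]$, put
\[
J^\ell_{uv}=\beta e^{-\ell_u-\ell_v},\qquad z(\ell)=\Big\langle\exp\sum_{uv\in E}(J^\ell_{uv}-\beta)\sigma_u\sigma_v\Big\rangle .
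\]
Let $\av\cdot_\ell$ and $\Gamma_\ell$ refer to the couplings $J^\ell$, and let $\chi_\ell(v)=\sum_y\Gamma_\ell(v,y)$. The function $z$ is a limit of ratios of partition functions. Differentiating their logarithms and using (Gr) shows that $z$ is nonincreasing in $\ell$ and in $\beta$.

Let $\sigma_B$ be a product of spins, and put $W(\ell,u)=z(\ell)\av{\sigma_u\sigma_B}_\ell$. Since $\sigma_u^2=1$, we have $\partial_{\ell_u}W(\ell,u)=-\sum_{v\sim u}J^\ell_{uv}W(\ell,v)$. Thus
\begin{equation}\label{step}
W(\ell,u)=W(\ell+\infty\one_u,u)+\int_0^\infty\sum_{v\sim u}J_{uv}^{\ell+r\one_u}\,W(\ell+r\one_u,v)\,dr .
\end{equation}

A \emph{history} with $k\ge0$ jumps is a walk $x=u_0,\dots,u_k$ together with holding times $r_0,\dots,r_{k-1}>0$. Put $\ell^j=\sum_{i<j}r_i\one_{u_i}$. We write $u=u_k$, $\ell=\ell^k$ and $\bar\ell=\ell+\infty\one_u$. Let $\nu^x$ be the measure on histories with density
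\[
z(\ell)\prod_{j<k}J^{\ell^{j+1}}_{u_ju_{j+1}}\,dr_j ,
\]
and let $q=z(\bar\ell)/z(\ell)\in[e^{-\beta\Delta},1]$. Iterating \eqref{step} gives
\begin{equation}\label{walk}
\av{\sigma_x\sigma_B}=\int q\,\av{\sigma_u\sigma_B}_{\bar\ell}\,d\nu^x,\qquad\text{and in particular}\qquad\Gamma(x,y)=\int q\,\one_{u=y}\,d\nu^x .
\end{equation}
The second formula holds because $\sigma_u$ is decoupled under $\av\cdot_{\bar\ell}$.

To justify the iteration, note that all terms are nonnegative, so the second formula holds with ``$\ge$''. Hence
\begin{equation}\label{mass}
\nu^x(u=y)\le e^{\beta\Delta}\Gamma(x,y),
\end{equation}
and $\nu^x$ has total mass at most $e^{\beta\Delta}\chi$. The remainder after $k$ iterations is at most the mass of the histories with $k$ jumps, which therefore tends to zero. The same formulas hold for the continuations of a given history, with $x$ replaced by $u$ and $\av\cdot$ by $\av\cdot_\ell$.

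\subsection{Proof of Proposition \ref{little}}
Let $\beta\in[\beta_c/2,\beta_c)$. Constants denoted by $C$ now depend only on $G$. For a finite set $F$, put $\nu^F=\sum_{x\in F}\nu^x$, and associate with each history the number
\[
H=\sum_{y\in F}\Gamma_\ell(u,y)\le\chi_\ell(u)\le\chi .
\]

\begin{claim}\label{escape}
Let $\eps\in(0,\frac14]$. If $\chi$ is large enough, then $\int H\,d\nu^F\le C\eps\chi^2|F|$ for all finite $F$.
\end{claim}

Assume the claim. Fix a small $\delta>0$, and choose $\beta'<\beta$ with $\chi(\beta')=\delta\chi$. On histories with $k$ jumps, the density of $q\nu^x$ at $\beta'$ is at least $(\beta'/\beta)^k$ times its density at $\beta$. Since $1-(\beta'/\beta)^k\le k(\beta-\beta')/\beta$,
\[
\av{\one_F,(\Gamma_\beta-\Gamma_{\beta'})\one_F}\le\frac{\beta-\beta'}\beta\int kq\,\one_{u\in F}\,d\nu^F\le\frac{C}{\delta\chi}\int H\,d\nu^F .
\]
For the last inequality we used \eqref{ode}, cut the history after each of its $k$ jumps, and summed over the continuations by \eqref{walk}. Taking $\eps=\delta^2$, we get $\av{\one_F,\Gamma_\beta\one_F}\le C\delta\chi|F|$ for all $F$. So the symmetric Markov kernel $\Gamma_\beta/\chi$ has conductance $\Phi_*\ge1-C\delta$. By Cheeger's inequality \cite[Chapter 6]{LyP}, its norm is at most $\sqrt{1-\Phi_*^2}\le\sqrt{2C\delta}$. This proves the proposition.\qed

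\begin{proof}[Proof of Claim \ref{escape}]
Let $R$ and $L$ be large. Call a history \emph{regular} if
\begin{enumerate}
\item[(a)] some $v\in B_R(u)$ satisfies $\chi-\chi_\ell(v)+(\Gamma\one_F)(v)\le\eps\chi$, and
\item[(b)] $\ell\le L$ on $B_R(u)$.
\end{enumerate}
We show that most histories are regular, and that few regular histories have a large value of $H$.

\smallskip\noindent\emph{Condition} (a). Apply \eqref{walk} with $\sigma_B=\sigma_a\sigma_v\sigma_y$. The integrand vanishes unless $u\in\{a,v,y\}$, so
\[
\av{\sigma_x\sigma_a\sigma_v\sigma_y}\le\int q\,\one_{u=a}\Gamma_{\bar\ell}(v,y)\,d\nu^x+\Gamma(x,v)\Gamma(a,y)+\Gamma(x,y)\Gamma(a,v).
\]
Together with \eqref{four}, this gives $\int q\,\one_{u=a}(\Gamma-\Gamma_{\bar\ell})(v,y)\,d\nu^x\le2\Gamma(x,v)\Gamma(a,y)$. Sum over $y$, and use $\chi_\ell\ge\chi_{\bar\ell}$ and the trivial bound from \eqref{walk}. We obtain
\[
\int q\,\one_{u=a}(\chi-\chi_\ell(v))\,d\nu^x\le\chi\min\{\Gamma(x,a),2\Gamma(x,v)\}\le2\chi\sqrt{\Gamma(x,a)\Gamma(x,v)} .
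\]
The vector $\sqrt{\Gamma(x,\cdot)}$ has squared norm $\chi$. Summing against $P^R(a,v)$ therefore gives
\[
\int\sum_vP^R(u,v)(\chi-\chi_\ell(v))\,d\nu^F\le C\rho^R\chi^2|F| .
\]
By \eqref{mass}, we also have
\[
\int\sum_vP^R(u,v)(\Gamma\one_F)(v)\,d\nu^F\le C\av{\Gamma\one_F,P^R\Gamma\one_F}\le C\rho^R\chi^2|F| .
\]
By Markov's inequality, (a) fails on a set of $\nu^F$-mass at most $C\eps^{-1}\rho^R\chi|F|$.

\smallskip\noindent\emph{Condition} (b). Suppose that $\ell_w>L$ for some $w\in B_R(u)$. Cut the history before and after the holding period in which $\ell_w$ passes $L$. The initial parts have total mass at most $C\chi|F|$. That holding period and the jump which ends it contribute a factor of at most $\Delta\beta e^{-L}$. The rest of the history ends in $B_R(w)$, and contributes at most $C\Delta^{R+1}$ by \eqref{mass}. So (b) fails on a set of mass at most $C\Delta^{R+1}e^{-L}\chi|F|$.

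Fix $R$, and then $L$, depending only on $\eps$ and $G$, so that the irregular histories have $\nu^F$-mass at most $\eps\chi|F|$.

\smallskip\noindent\emph{Regular histories.} Let $\mathcal B$ be the set of regular histories with $H>3\eps\chi$. Sample a history from the probability measure $q\nu^x/\chi$. Let $Y_k$ be the conditional probability that it ends in $F$, given its first $k$ jumps and holding times. If it has fewer than $k$ jumps, we condition on the whole history. Then $(Y_k)$ is a martingale with values in $[0,1]$, and so
\begin{equation}\label{qv}
\sum_{k\ge0}\E(Y_{k+R}-Y_k)^2\le R .
\end{equation}
By \eqref{walk}, on the event that there are at least $k$ jumps, the initial part with $k$ jumps has density $\chi_\ell(u)/\chi$ with respect to $\nu^x$, and $Y_k=H/\chi_\ell(u)$.

Suppose that this initial part lies in $\mathcal B$, so that $Y_k>3\eps$, and let $v$ be as in (a). Consider the continuations that follow a fixed geodesic to $v$ in $j\le R$ jumps, with holding times at most $1/(8\beta\Delta R)$. They lower the sum of the couplings by at most $\frac18$. By (Le), the derivative of $\chi_\ell(v)$ in any one coupling is at most $2\chi$. Hence the new local time $\ell'$ satisfies $\chi_{\ell'}(v)\ge(1-\eps)\chi-\chi/4\ge\chi/2$, and
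\[
Y_{k+j}\le\frac{(\Gamma\one_F)(v)}{\chi/2}\le2\eps .
\]
By (b) and the bound $\chi_{\ell'}(v)/\chi_\ell(u)\ge\frac12$, these continuations have conditional probability at least $c_1$, where $c_1>0$ depends only on $G$, $R$ and $L$. The conditional mean of $(Y_{k+R}-Y_k)^2$ is at least that of $(Y_{k+j}-Y_k)^2$, and so it is at least $c_1\eps^2$.

On $\mathcal B$ we have $\chi_\ell(u)/\chi>3\eps$. Thus \eqref{qv} gives $\nu^x(\mathcal B)\le R/(3c_1\eps^3)$, which does not depend on $\chi$. Altogether,
\[
\int H\,d\nu^F\le3\eps\chi\cdot C\chi|F|+\chi\cdot\eps\chi|F|+\chi\cdot\frac{R|F|}{3c_1\eps^3} .
\]
For large $\chi$ this is at most $C\eps\chi^2|F|$.
\end{proof}

\section{Growing graphs}

We now prove Theorem \ref{grow}. Call an edge $xy$ with $x\in S$ and $y\notin S$ \emph{downward} if $d(o,y)=d(o,x)+1$. Sum the growing condition over the vertices of a finite set $S$. The inner edges of $S$ make a nonpositive contribution, so, as observed in \cite{Bi},
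\begin{equation}\label{down}
\#\{\text{downward edges of }\partial S\}-\#\{\text{other edges of }\partial S\}\ge|S| .
\end{equation}

\subsection{Low temperatures}
Take a proper coloring $\mathrm{col}:V\to\{0,\dots,\Delta\}$, and define the height $h(x)=(\Delta+1)d(o,x)+\mathrm{col}(x)$. The heights of two neighbors differ by at least $1$ and at most $2\Delta+1$. Order $\Lambda$ by increasing height, breaking ties arbitrarily, and let $\cF_x$ be generated by the spins that precede $x$. Put $\delta=\eps/2$, $\lambda=\Delta/\delta$ and $w_x=\lambda^{h(x)}$. The martingale decomposition along this order reads
\begin{equation}\label{mart}
\Cov(f,M_w)=\sum_x\mu\big[D_x\Cov(f,\sigma_x\mid\cF_x)\big],\qquad D_x=w_x+\sum_{y>x}w_yI_{xy},
\end{equation}
where $I_{xy}=\mu(\sigma_y=+\mid\cF_x,\sigma_x=+)-\mu(\sigma_y=+\mid\cF_x,\sigma_x=-)$.

We bound $I_{xy}$ by the Peierls argument of \cite{Bi}. Under $\mu(\cdot\mid\cF_x,\sigma_x=-)$, reveal the neighbors of $x$ in $\{y\in\Lambda:y>x\}$ and their minus components in this set. The remaining spins are separated from $x$ by plus spins, so they dominate their law given $\cF_x$ and $\sigma_x=+$. Hence $I_{xy}$ is at most the probability that $y$ lies in a revealed component.

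All downward edges of such a component $S$ lead to plus spins. By \eqref{down}, flipping $S$ shows that a given $S$ occurs with probability at most $e^{-2\beta|S|}$. At most $\Delta^{2k}$ connected sets of size $k$ contain a given vertex. For $\beta\ge\beta_0(\Delta,\eps)$ we conclude that
\[
\frac{D_x}{w_x}\le1+\Delta\sum_{k\ge1}k\big(\Delta^2\lambda^{2\Delta+1}e^{-2\beta}\big)^k\le1+\delta .
\]

Let $f$ be increasing. Since $|\mu_x\sigma_x|\le1$, the function $\sum_{y\sim x,\,y>x}\sigma_y-\mu_x\sigma_x$ is increasing once $\cF_x$ is given. Write $\sigma_x=(\sigma_x-\mu_x\sigma_x)+\mu_x\sigma_x$. Then FKG and \eqref{total} give
\[
\mu[\Cov(f,\sigma_x\mid\cF_x)]\le\mu[\Cov_x(f,\sigma_x)]+\sum_{y\sim x,\ y>x}\Cov(f,\sigma_y).
\]
Also $\sum_{x\sim y,\,x<y}w_x\le\delta w_y$. The conditional covariances in \eqref{mart} are nonnegative, so
\[
\Cov(f,M_w)\le(1+\delta)\big(\cD(f,M_w)+\delta\Cov(f,M_w)\big).
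\]
Lemma \ref{criterion} thus applies with $\gamma=1-2\delta=1-\eps$.

By \eqref{down}, $|B_{r+1}(o)|\ge(1+1/\Delta)|B_r(o)|$, so a ball $B_r(o)$ with $n$ vertices has $r\le C\log n$. On this ball $w(\Lambda)/\min w\le n\lambda^{(\Delta+1)(r+1)}$. This proves part (a).\qed

\subsection{Intermediate temperatures}
We modify the tree with expander levels from \cite[Section 5.2]{Bi}, by inserting long binary stretches that screen the boundary.

In a binary tree with plus boundary, a vertex $j$ levels above the boundary exerts a field $h_j$ on its parent, where $h_0=\beta$ and $\tanh h_{j+1}=\tanh\beta\,\tanh2h_j$. At $\beta_1=\operatorname{artanh}\frac12$ the recursion reads $\tanh h_{j+1}=\tanh h_j/(1+\tanh^2h_j)$, so $h_j\to0$. By continuity, we can choose $k\ge1$ and an interval $I=(\beta_1,\beta_2)\subset(\frac12,1)$ on which $h_k\le\beta/32$.

Fix a large $d\ge32$. For every large even $N$ there is a $d$-regular graph on $N$ vertices in which $|\partial S|\ge d|S|/4$ whenever $|S|\le N/2$ \cite{Bol}. Take the rooted tree in which a vertex has $d+2$ children if its level is a multiple of $k+1$, and two children otherwise. Place such a $d$-regular graph on every large enough level of the first kind. The resulting graph is growing and has bounded degree. Every vertex is the root of a binary subtree, and the binary tree has critical point $\beta_1$. So $\beta_*\le\beta_1$ by (Gr).

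Let $X$ be an expander level, at distance $r$ from the root, and let $N=|X|$. The ball $\Lambda=B_{r+k}(o)$ has $n\le CN$ vertices. Let $\beta\in I$. Summing over the spins below $X$ produces a field $(d+2)h_k\le\beta d/16$ at each vertex of $X$. Each vertex of $X$ also has one edge to its parent. If $N_+$ is the number of plus spins in $X$, then
\[
\frac{\mu(N_+=N/2)}{\mu(N_+=0)}\le2^N\exp\Big(-\frac{\beta dN}4+\frac{\beta dN}{16}+\beta N\Big)\le e^{-N}.
\]
Take $f=\one\{N_+<N/2\}$. Then $\cD(f,f)\le N\mu(N_+=N/2)$. Since $\mu(N_+=N)\ge\mu(N_+=0)$, we have $\Var f\ge\frac12\mu(N_+=0)$. Hence $\cg\le2Ne^{-N}$, which proves part (b).\qed

\end{document}
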